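\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\Olog}{\Omega^{\mathrm{log}}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{definition}
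\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\title{Extending one-forms in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish logarithmic extension of one-forms for singular schemes over a $p$-adic discrete valuation ring whose generic fiber has rational singularities. The result applies to $+$-regular schemes that are log smooth in codimension two. It also applies, in every dimension, when the special fiber is $F$-rational, or is Cohen--Macaulay and klt with $p>5$. In place of the Cartier operator, the proof uses a division of one-forms by $p$ on the absolute integral closure and a Galois-theoretic criterion for a form to be logarithmic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
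\tableofcontents

\section{Introduction}

Let $\oo$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with fraction field $K$ and perfect residue field $k$. By a \emph{model} we mean a normal integral separated scheme that is flat and of finite type over $\oo$. Consider a relative one-form on a model $X$ that has no poles in codimension one on the generic fiber $X_K$, and has at most logarithmic poles along the components of the special fiber $X_k$. Does it keep these properties on every birational modification? Equivalently, is the inclusion
\[
f_*\Omega^{[1]}_{Y/\oo}(\log Y_k)\hookrightarrow \Omega^{[1]}_{X/\oo}(\log X_k)
\]
an equality for every proper birational morphism $f\colon Y\to X$ of models? If so, we say that the \emph{logarithmic extension theorem for one-forms} holds on $X$. When $X_k$ is reduced, the sheaf on the right is the reflexive hull of $\Omega^1_{X/\oo}$. The question is then whether the $p$-adic integrality of a form can be tested on the smooth locus of a single singular model.

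Over a field, much is known. In characteristic zero, forms of all degrees extend on klt singularities \cite{GKK10,GKKP11} and on rational singularities \cite{KeS21}. In characteristic $p$, Graf \cite{Gra21} treated surfaces, and Kawakami \cite{Kaw22} reduced the problem to the surjectivity of the reflexive Cartier operator. Using this criterion, Kawakami and Sato \cite{KS25} proved logarithmic extension of one-forms on strongly $F$-regular varieties, and on klt threefolds when $p>41$. Recently, Kawakami \cite{Kaw26} generalized the former result to $F$-rational varieties that are $F$-pure in codimension two. He also showed that $1$, $d-1$ and $d$ are the only positive degrees in which extension holds on all strongly $F$-regular $d$-folds.

In mixed characteristic, the counterpart of strong $F$-regularity is \emph{$+$-regularity}: the local rings are direct summands of all their finite extensions. This notion underlies the minimal model program for arithmetic threefolds \cite{BMP+23,TY23}. We know of no earlier extension theorem for these singularities below the top degree. Hodge theory on $X_K$ says nothing about divisors over $X_k$, and the Cartier operator exists only modulo $p$. Our first result is the following.

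\begin{theo}[see Theorem \ref{thm:key} for the general form]\label{thm:A}
Let $X$ be a $+$-regular model that is log smooth in codimension two and whose generic fiber has rational singularities. Then the logarithmic extension theorem for one-forms holds on $X$.
\end{theo}

There is no restriction on $p$, on the dimension, or on the ramification of $\oo$. The conclusion covers wildly ramified components of $Y_k$, and no resolution of $X$ is assumed to exist. The condition in codimension two holds whenever $X_k$ is normal. It cannot be omitted, even for regular $X$ (Example \ref{eg:cusp}). We treat only one-forms; the methods below do not settle the problem in higher degrees.

\subsection{\texorpdfstring{$F$}{F}-rational and klt special fibers}
The proof needs much less than $+$-regularity, and what it needs can be checked on the special fiber.

\begin{theo}\label{thm:B}
Let $X$ be a model whose generic fiber has rational singularities. Suppose that $X_k$ satisfies $(S_3)$ and is $F$-rational in codimension two. Then the logarithmic extension theorem for one-forms holds on $X$. In particular, it holds in each of the following cases:
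\begin{enumerate}
\item $X_k$ is $F$-rational.
\item $X_k$ is Cohen--Macaulay and klt, and $p>5$.
\item $X_k$ is a klt threefold, and $p>5$.
\end{enumerate}
\end{theo}

Thus the situation is better than in characteristic $p$. There, one-forms need not extend on $F$-rational varieties, whatever $p$ is \cite[Theorem D(3)]{Kaw26}. The bound $p>41$ in \cite[Theorem B]{KS25} comes from a condition in codimension three, quasi-$F$-injectivity, which is not needed here.

\subsection{Integral structures and liftable forms}
We record two consequences. The first says that mildly singular models compute a canonical lattice of one-forms. The second is a statement in characteristic $p$.

\begin{theo}\label{thm:C}
\leavevmode
\begin{enumerate}
\item Let $X$ and $X'$ be proper models with the same function field. Suppose that each of them is log smooth, or is as in Theorem \ref{thm:A} or Theorem \ref{thm:B}. Then
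\[
H^0\bigl(X,\Omega^{[1]}_{X/\oo}(\log X_k)\bigr)=H^0\bigl(X',\Omega^{[1]}_{X'/\oo}(\log X'_k)\bigr).
\]
\item Let $X$ be as in Theorem \ref{thm:B}. If a reflexive one-form on $X_k$ lifts to a reflexive relative one-form on $X$, then it has at most a logarithmic pole along every divisor over $X_k$.
\end{enumerate}
\end{theo}

\subsection{Strategy of proofs}
Let $X=\Spec A$, let $L$ be its function field, and let $B=A^+$ be the integral closure of $A$ in an algebraic closure $\ol L$. Put $W=W(k)$. The module $\Omega^1_{B/W}$ is $p$-divisible, and its $p$-torsion is generated by a canonical element $\dlog p$. For $a\in A$ and $\alpha^p=a$, the form $\alpha^{p-1}d\alpha$ is a natural candidate for $da/p$. It depends on $\alpha$ and is not additive in $a$. We show that both defects lie in $B_r\dlog p$ for every $r$, where
\[
B_0=B,\qquad B_{r+1}=\{x\in B\mid x^p\in A+pB_r\}.
\]
These subrings have two properties. First, $B_r/B_{r+1}$ is a Frobenius twist of $B/(A+pB)$, whose depth is controlled by $+$-regularity. Second, the elements of $B_r$ are Galois invariant modulo $p^{1/p+\dots+1/p^r}$.

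Now take a reflexive form $\omega$. Away from a subset of codimension three we can divide $\omega$ by $p$ modulo $B_r\dlog p$. By the first property and Bhatt's vanishing theorems \cite{Bha20}, the result extends across that subset. By the second, it is Galois invariant to a precision which tends to $p^{1/(p-1)}$. The following criterion shows that this precision is exactly what is needed.

\begin{theo}\label{thm:D}
Let $V$ be the local ring of a model at a generic point of its special fiber, and let $L$ be the fraction field of $V$. Let $\ol V$ be a valuation ring of $\ol L$ extending $V$, with valuation $v$ normalized by $v(p)=1$ and decomposition group $D\subset\Gal(\ol L/L)$. For $\omega\in\Omega^1_{L/K}$, the following are equivalent:
\begin{enumerate}
\item $\omega$ is logarithmic along $V$, that is, $\omega\in\sum_{u\in L^\times}V\dlog u$.
\item For every real number $s<1/(p-1)$, there is a lift $m\in\Omega^1_{\ol V/W}$ of $\omega/p\in\Omega^1_{\ol L/K}$ such that
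\[
\sigma m-m\in\{x\in\ol V\mid v(x)\geq s\}\cdot\dlog p\qquad\text{for all }\sigma\in D.
\]
\end{enumerate}
\end{theo}

Several ideas come from earlier work. The reduction to small codimension by a depth argument follows \cite{Kaw22,KS25}, where the sheaves $B_n\Omega^1$ play a role similar to that of our $B/B_r$. The use of differentials of absolute integral closures goes back to Fontaine \cite{Fon82}; see also Beilinson \cite{Bei12}. Theorem \ref{thm:D} may be viewed as an exact integral version of Hyodo's description of one-forms as Galois cohomology classes \cite{Hyo86} (see also \cite{He25}), and the lattice in (1) is the unit ball of Temkin's K\"ahler seminorm \cite{Tem16}. Its proof adapts Le Borgne's method for the optimal Ax--Sen--Tate theorem \cite{LB10}.

\section{Preliminaries}

\subsection{Notation and terminology}
The following conventions are in force throughout.
\begin{itemize}
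\item We fix a uniformizer $\pi$ of $\oo$ and regard $W=W(k)$ as a subring of $\oo$, so that $\oo=W[\pi]$.
\item The function field of the model under discussion is $L$, and $G=\Gal(\ol L/L)$. For a subring $A\subset L$, we write $A^+$ for its integral closure in $\ol L$. For a model $Z$, these rings form a quasi-coherent sheaf $\sO_Z^+$. We put $\ol\oo=\oo^+$ and $\ol K=\ol\oo[1/p]$.
\item Real valuations are normalized by $v(p)=1$, and $|x|=p^{-v(x)}$.
\item We fix compatible primitive roots of unity $\zeta_{p^n}\in\ol\oo$ and denote the cyclotomic character by $\chi$. We put $\xi=\zeta_p-1$, so $v(\xi)=1/(p-1)$.
\item We fix $\rho\in\ol\oo$ with $\rho^p=p$, and $\varpi_r\in\ol\oo$ with $v(\varpi_r)=\sum_{i=1}^r p^{-i}$ for $r\geq 0$. Thus $\varpi_r$ divides $\xi$, and $v(\varpi_r)\to 1/(p-1)$.
\item A prime divisor on a model is \emph{vertical} if it lies in the special fiber, and \emph{horizontal} otherwise.
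\end{itemize}

\subsection{Logarithmic differentials}
For a ring $A$ with $\oo\subset A\subset L$, set
\[
\Olog_{A/W}\coloneqq\frac{\Omega^1_{A/W}\oplus\bigl(A\otimes_\Z A[1/p]^\times\bigr)}{\bigl\langle(du,-u\otimes u)\mid u\in A\cap A[1/p]^\times\bigr\rangle},
\qquad
\Olog_{A/\oo}\coloneqq\Olog_{A/W}/A\dlog\pi,
\]
where $\dlog u$ is the class of $1\otimes u$. On a model $X$, sheafification gives Zariski sheaves $\Olog_{X/W}$ and $\Olog_{X/\oo}$. These are the differentials of the log structure $\sO_X\cap\sO_X[1/p]^\times$ in the sense of \cite{Kat89}.

For the local ring $V$ of a prime divisor, let $\Lambda(V)$ be the image of $\Olog_{V/\oo}$ in $\Omega^1_{L/K}$. It equals $\Omega^1_{V/K}$ for a horizontal divisor, and $\sum_{u\in L^\times}V\dlog u$ for a vertical one. If $\pi$ is a uniformizer of $V$, then $\Lambda(V)=\Omega^1_{V/\oo}$.

\begin{defn}
Let $X$ be a model.
\begin{enumerate}
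\item The sections of $\Omega^{[1]}_{X/\oo}(\log X_k)$ over a nonempty open set are the elements of $\Omega^1_{L/K}$ that lie in $\Lambda(\sO_{X,E})$ for every prime divisor $E$ meeting that set.
\item We call $X$ \emph{log smooth} at a point if, on a neighborhood of that point, the above log structure is fine and log smooth over $(\Spec\oo,\oo\setminus\{0\})$. We call $X$ \emph{log smooth in codimension two} if this holds at all $x\in X_k$ with $\dim\sO_{X,x}\leq2$.
\end{enumerate}
\end{defn}

\begin{rem}\label{rem:logsmooth}
A model that is smooth over $\oo$, or over $\oo[u_1,\dots,u_l]/(u_1\cdots u_l-\pi^n)$, is log smooth \cite[Theorem 11.6]{Kat94}. Let $U$ be the log smooth locus of a model. Then $U_K$ is smooth and $\Olog_{U/\oo}$ is locally free \cite[Proposition 3.10]{Kat89}. Comparing stalks in codimension one gives
\[
\Olog_{U/\oo}=\Omega^{[1]}_{U/\oo}(\log U_k).
\]
In particular, by functoriality of $\Olog$, the logarithmic extension theorem holds on log smooth models.
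\end{rem}

\subsection{\texorpdfstring{$+$}{+}-regularity}

\begin{defn}
A model $X$ is \emph{$+$-regular} if, for every $x\in X_k$, every finite extension $\sO_{X,x}\subset S$ of domains splits as a map of $\sO_{X,x}$-modules.
\end{defn}

We use two vanishing theorems. The second is due to Bhatt and Lurie.

\begin{thm}[{\cite[Theorems 1.1 and 1.11]{Bha20}}]\label{thm:Bhatt}
\leavevmode
\begin{enumerate}
\item Let $R$ be an excellent local domain with $p$ in its maximal ideal. Then every system of parameters of $R/pR$ is a regular sequence on $R^+/pR^+$.
\item Let $Z\to\Spec R$ be a proper morphism of $p$-torsion-free Noetherian schemes. Then there is a finite cover $Z'\to Z$ such that the pullback $R\Gamma(Z,\sO_Z/p)\to R\Gamma(Z',\sO_{Z'}/p)$ factors through $H^0(Z',\sO_{Z'})/p$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:Bhatt}
Let $X=\Spec A$ be a model and let $B=A^+$.
\begin{enumerate}
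\item If $\Sigma\subset X_k$ is closed of codimension at least three in $X$, then $H^i_\Sigma(B)=0$ for $i\leq2$. Hence $H^i_\Sigma(B/\pi B)=H^i_\Sigma(B[1/p]/B)=0$ for $i\leq1$.
\item If $Z\to X$ is a proper birational morphism of models, then
\[
R\Gamma\bigl(Z,\sO_Z^+[1/p]/\sO_Z^+\bigr)=B[1/p]/B.
\]
\end{enumerate}
\end{cor}

\begin{proof}
For (1), choose $x_1,x_2$ in the ideal of $\Sigma$ so that $(p,x_1)$ and $(p,x_1,x_2)$ have height at least two and three, respectively. Theorem \ref{thm:Bhatt}(1), applied to the local rings of $A$, shows that $p,x_1,x_2$ is a weakly regular sequence on $B$. This gives the first vanishing. The others follow from the long exact sequences, as $R\Gamma_\Sigma(B[1/p])=0$.

For (2), apply Theorem \ref{thm:Bhatt}(2) to the normalizations of $Z$ in the finite extensions of $L$. Passing to the colimit gives $R\Gamma(Z,\sO_Z^+/p)=B/pB$. By induction the same holds modulo $p^n$, and we take the colimit over $n$.
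\end{proof}

\subsection{Differentials of absolute integral closures}\label{subsec:Omega}
For the rest of this section, $A$ denotes the ring of an affine open subset of a model, or a local ring of a model. In this subsection, $B$ is either $A^+$ or a valuation ring $\ol V$ as in Theorem \ref{thm:D}. We abbreviate $\Omega_B\coloneqq\Omega^1_{B/W}$ and define a $B$-linear map
\[
\iota\colon B[1/p]\to\Omega_B,\qquad\iota(b/p^n)=b\,\zeta_{p^n}^{-1}d\zeta_{p^n}.
\]
For $\sigma\in G$ preserving $B$, we have $\sigma\iota(y)=\iota(\chi(\sigma)\sigma y)$.

We recall Fontaine's results \cite[Th\'eor\`eme 1 and \S2]{Fon82}. The same map $\iota\colon\ol K\to\Omega_{\ol\oo}$ is surjective with kernel $\xi^{-1}\ol\oo$. Moreover, if $W[a]\subset\ol\oo$ is a discrete valuation ring, then the annihilator of $da\in\Omega_{\ol\oo}$ is generated by the different of $W[a]$ over $W$.

\begin{lem}\label{lem:Omega}
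The sequence
\[
0\to B[1/p]/\xi^{-1}B\xrightarrow{\ \iota\ }\Omega_B\to\Omega_B[1/p]\to0
\]
is exact.
\end{lem}

\begin{proof}
Since $B$ is integrally closed in $\ol L$, Frobenius induces a bijection $B/\rho B\to B/pB$, and likewise for $\ol\oo$. The $p$-adic completions of these rings are therefore perfectoid, and the cotangent complex satisfies $\mathbb L_{B/\ol\oo}\otimes^{\mathbf L}_\Z\Z/p=0$ \cite[Lemmas 3.10 and 3.14]{BMS18}. So $p$ acts invertibly on the first and last modules of the exact sequence
\[
H_1(\mathbb L_{B/\ol\oo})\to B\otimes_{\ol\oo}\Omega_{\ol\oo}\to\Omega_B\to\Omega^1_{B/\ol\oo}\to0.
\]
The second module is $B[1/p]/\xi^{-1}B$. Hence $\Omega^1_{B/\ol\oo}=\Omega_B[1/p]$, and only injectivity remains to be proved.

If $B=\ol V$, then $H_1(\mathbb L_{B/\ol\oo})=H_1(\mathbb L_{\ol L/\ol K})=0$. If $B=A^+$ and $\iota(y)=0$, it follows that $\xi y\in B[1/p]$ lies in every $\ol V$ over a height one prime of $A$ containing $p$. Since $A$ is normal, $\xi y\in B$.
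\end{proof}

Logarithmic forms make sense in $\Omega_B$. Given $u\in B\cap B[1/p]^\times$, choose $n$ with $p^n\in uB$ and $a\in B$ with $a^{p^n}=u$, and put
\[
\dlog u\coloneqq(p^n/a)\,da\in\Omega_B.
\]
This does not depend on $a$, because $p^nd\zeta_{p^n}=0$. It does not depend on $n$, because $(p^n/b^p)\,d(b^p)=(p^{n+1}/b)\,db$. We have $u\dlog u=du$, and the Leibniz rule gives $\dlog(uu')=\dlog u+\dlog u'$. Thus $\dlog$ extends to $B[1/p]^\times$, and we obtain a natural $A$-linear map
\[
\lambda\colon\Olog_{A/W}\to\Omega_{A^+}.
\]
The same definition applies to $\ol\oo$. We write
\[
\eps\coloneqq\dlog p=\rho^{p-1}d\rho .
\]
This element is Galois invariant.

\begin{lem}\label{lem:constants}
\leavevmode
\begin{enumerate}
\item We have $\eps=\iota(y)$ for some $y\in\ol K$ such that $|p\xi y-w|<1$ for some $w\in W^\times$.
\item The kernel of $p$ on $\Omega_B$ is $B\eps\cong B/pB$, and $B\dlog\zeta_p=\xi B\eps$.
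\item There is a nonzero $c\in\oo$ such that $c\dlog\pi=0$ in $\Olog_{A/W}$ and the annihilator of $\dlog\pi\in\Omega_B$ is $cB$.
\end{enumerate}
\end{lem}

\begin{proof}
The annihilator of $d\rho\in\Omega_{\ol\oo}$ is $p\rho^{p-1}\ol\oo$, so that of $\eps$ is $p\ol\oo$. Therefore $\eps=\iota(y)$ with $p\xi y$ a unit. For $\sigma\in\Gal(\ol K/W[1/p])$, the invariance of $\eps$ gives $|\chi(\sigma)\sigma y-y|<|y|$, and we also have $|\sigma\xi-\chi(\sigma)\xi|<|\xi|$. Hence the residue class of $p\xi y$ is Galois invariant and lies in $k$. This proves (1). Assertion (2) follows from Lemma \ref{lem:Omega}, since $\dlog\zeta_p=\iota(1/p)$.

For (3), take $c=\pi h'(\pi)$, where $h$ is the minimal polynomial of $\pi$ over $W$. Then $c\dlog\pi=h'(\pi)d\pi=0$. By Lemma \ref{lem:Omega}, it is enough to compute the annihilator in $\Omega_{\ol\oo}\cong\ol K/\ol\oo$. If $\oo=W$, then $\dlog\pi=\eps$. Otherwise $\pi\dlog\pi=d\pi$ is nonzero with annihilator $h'(\pi)\ol\oo$. In both cases the annihilator of $\dlog\pi$ is $c\ol\oo$.
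\end{proof}

\subsection{Division by \texorpdfstring{$p$}{p}}
Let $B=A^+$, and define
\[
B_0\coloneqq B,\qquad B_{r+1}\coloneqq\{x\in B\mid x^p\in A+pB_r\}.
\]
We write $\varphi^e_*$ for restriction of scalars along the $e$-th iterate of the Frobenius of $A/pA$. Since $A$ is normal, $B\cap L=A$.

\begin{prop}\label{prop:filtration}
For every $r\geq0$, the following hold.
\begin{enumerate}
\item $B_r$ is a $G$-stable $A$-subalgebra of $B$. It contains $B_{r+1}$, the ideal $\xi B$, and all $p$-th roots of elements of $A$. Its formation commutes with localization of $A$.
\item $\sigma x-x\in\varpi_rB$ for all $x\in B_r$ and $\sigma\in G$.
\item $B_r/B_{r+1}\cong\varphi^{r+1}_*\bigl(B/(A+pB)\bigr)$ as $A$-modules.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $r$ throughout.

(1) The inclusion $B_r\subset B_{r-1}$ implies $B_{r+1}\subset B_r$. For $x,y\in B_{r+1}$ we have
\begin{equation}\label{eq:binomial}
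(x+y)^p=x^p+y^p+pQ(x,y),\qquad Q\in\Z[X,Y],
\end{equation}
and $Q(x,y)\in B_r$. Hence $x+y\in B_{r+1}$. As $A+pB_r$ is a $G$-stable ring containing $A$, the set $B_{r+1}$ is $G$-stable, is closed under products, and contains $A$ and the $p$-th roots of its elements. It contains $\xi B$ because $\xi^pB=p\xi B\subset pB_r$. Finally, let $S\subset A$ be a multiplicative set. If $x\in S^{-1}B$ and $x^p\in S^{-1}(A+pB_r)$, then $ax\in B_{r+1}$ for some $a\in S$. This gives the compatibility with localization.

(2) The case $r=0$ is trivial. For $r\geq1$, write $x^p=a+px'$ with $a\in A$ and $x'\in B_{r-1}$. Then
\[
\prod_{i=0}^{p-1}(\sigma x-\zeta_p^ix)=p(\sigma x'-x')\in p\varpi_{r-1}B=\varpi_r^pB.
\]
In any valuation ring of $\ol L$ containing $B$, one of the $p$ factors is thus divisible by $\varpi_r$. The factors are congruent modulo $\xi$, so $\sigma x-x$ is divisible by $\varpi_r$ in that ring. The intersection of these valuation rings is $B$.

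(3) The map $B\to B/(A+pB)$, $x\mapsto x^p$, is additive and surjective with kernel $B_1$. This is the case $r=0$. For $r\geq1$ and $x\in B_r$, write $x^p=a+px'$ as above. Since $B\cap L=A$, the element $x'$ is unique modulo $A$. We therefore have a map
\[
\delta\colon B_r\to B_{r-1}/B_r,\qquad x\mapsto x'.
\]
It is additive by \eqref{eq:binomial}, it satisfies $\delta(bx)=b^p\delta(x)$ for $b\in A$, and its kernel is $B_{r+1}$. It is surjective, because for $x'\in B_{r-1}$ any $p$-th root of $px'$ lies in $B_r$. Hence $B_r/B_{r+1}\cong\varphi_*(B_{r-1}/B_r)$.
\end{proof}

Since $p\eps=0$, multiplication by $p$ defines a map $\Omega_B/B_r\eps\to\Omega_B$. By Lemma \ref{lem:constants}(2) and the inclusion $pB\subset B_r$, its kernel is $B\eps/B_r\eps\cong B/B_r$.

\begin{prop}\label{prop:tau}
For every $r\geq0$, there is an $A$-linear map
\[
\tau_r\colon\Olog_{A/W}\to\Omega_B/B_r\eps,
\]
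compatible with localization, with the following properties:
\begin{enumerate}
\item $p\,\tau_r=\lambda$.
\item If the class of $m\in\Omega_B$ lies in the image of $\tau_r$, then $\sigma m-m\in\varpi_rB\eps$ for all $\sigma\in G$.
\end{enumerate}
\end{prop}

\begin{proof}
For $a\in A$ with $a=\alpha^p$, and for $u\in A[1/p]^\times$, we set
\begin{equation}\label{eq:tau}
\tau_r(da)=\alpha^{p-1}d\alpha,\qquad\tau_r(\dlog u)=\dlog u^{1/p}.
\end{equation}
Multiplying the chosen roots by $\zeta_p$ changes the right-hand sides by $a\dlog\zeta_p$ and $\dlog\zeta_p$, respectively. These lie in $\xi B\eps\subset B_r\eps$, so the choices do not matter. The Leibniz rule, the multiplicativity in $u$, and the relation $\tau_r(du)=u\,\tau_r(\dlog u)$ are immediate.

We check additivity in $a$. Let $\alpha,\beta,\gamma$ be $p$-th roots of $a,b,a+b\in A$. Define $P\in\Z[X,Y,Z]$ by
\[
(X+Y-Z)^p=X^p+Y^p-Z^p+pP.
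\]
Put $z=\alpha+\beta-\gamma$ and $P_0=P(\alpha,\beta,\gamma)$. Then $P_0\in B_r$ by Proposition \ref{prop:filtration}(1). We differentiate the polynomial identity, divide by $p$, and then substitute, to obtain
\[
z^{p-1}dz=\alpha^{p-1}d\alpha+\beta^{p-1}d\beta-\gamma^{p-1}d\gamma+dP_0.
\]
On the other hand, $z^p=pP_0$, so $z=\rho h$ with $h\in B$ and $h^p=P_0$. Hence
\[
z^{p-1}dz=ph^{p-1}dh+h^p\rho^{p-1}d\rho=dP_0+P_0\eps.
\]
Comparing the two formulas gives
\[
\alpha^{p-1}d\alpha+\beta^{p-1}d\beta-\gamma^{p-1}d\gamma=P_0\eps\in B_r\eps.
\]
Thus $a\mapsto\tau_r(da)$ is a derivation.

Every $w\in W$ can be written as $w_0^p+pw_1$ with $w_0,w_1\in W$. The derivation sends it to $w_0^{p-1}dw_0+dw_1=0$. So $\tau_r$ is well defined, and (1) holds by construction.

In (2), the element $m$ is the sum of an $A$-linear combination of the forms in \eqref{eq:tau} and an element $x\eps$ with $x\in B_r$. The automorphism $\sigma$ changes the former by an element of $\xi B\eps$. By Proposition \ref{prop:filtration}(2), it changes the latter by an element of $\varpi_rB\eps$.
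\end{proof}

\section{Extending one-forms}

Here we prove Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}, taking Theorem \ref{thm:D} for granted. Its proof, in Sections \ref{sec:Kummer} and \ref{sec:criterion}, does not use this section.

\begin{lem}\label{lem:Hartogs}
Let $X=\Spec A$ be a model, let $B=A^+$, and let $\Sigma\subset X_k$ be closed of codimension at least three in $X$. Suppose that
\begin{equation}\label{eq:star}
H^2_\Sigma(A/\pi A)\to H^2_\Sigma(B/\pi B)\quad\text{is injective.}
\end{equation}
Then $H^1_\Sigma(B/B_r)=0$ for all $r\geq0$, and $H^1_\Sigma\bigl(B[1/p]/(A+cB)\bigr)=0$ for all nonzero $c\in\oo$.
\end{lem}

\begin{proof}
Since $B/A$ has no $\pi$-torsion, the sequence
\[
0\to A/\pi A\to B/\pi B\to B/(A+\pi B)\to0
\]
is exact. Corollary \ref{cor:Bhatt}(1) and \eqref{eq:star} give $H^1_\Sigma(B/(A+\pi B))=0$. The module $B/(A+cB)$ is an iterated extension of copies of $B/(A+\pi B)$, so $H^1_\Sigma(B/(A+cB))=0$ as well. Together with $H^1_\Sigma(B[1/p]/B)=0$, this proves the second assertion. For the first, take $c=p$ and use Proposition \ref{prop:filtration}(3), noting that local cohomology commutes with $\varphi_*$.
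\end{proof}

\begin{thm}\label{thm:key}
Let $X=\Spec A$ be a model, let $U\subset X$ be a nonempty open subset with $U_K$ smooth, and let $\omega\in H^0(U,\Olog_{X/\oo})$. Suppose that
\begin{enumerate}
\item $\Sigma\coloneqq X_k\setminus U$ has codimension at least three in $X$,
\item the condition \eqref{eq:star} holds, and
\item $\omega|_{U_K}$ extends to a regular form on a resolution of $X_K$.
\end{enumerate}
Then $\omega$ defines a global section of $\Omega^{[1]}_{Y/\oo}(\log Y_k)$ for every proper birational morphism $Y\to X$ of models.
\end{thm}

\begin{proof}
Condition (3) does not depend on the resolution, so $\omega$ is regular along the horizontal divisors of $Y$. It remains to treat the vertical ones.

Choose a resolution of $X_K$ that is the blowup of a closed subscheme disjoint from $U_K$. Let $Z\to X$ be the normalized blowup of the closure of this subscheme. Then $Z_K$ is smooth and $Z\to X$ is an isomorphism over $U$. We regard $U$ as an open subset of both $X$ and $Z$.

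Let $\cM$ be the quasi-coherent sheaf on $Z$ whose sections over an affine open subset $\Spec R$ are $\Omega_{R^+}$. Let $\cT\subset\cM$ be its $p$-power torsion. By Lemma \ref{lem:Omega}, we have $\cT\cong\sO_Z^+[1/p]/\xi^{-1}\sO_Z^+$ and $\cM/\cT=\cM[1/p]$. Put $B=A^+$, and let $T$ be the $p$-power torsion of $\Omega_B$. Corollary \ref{cor:Bhatt}(2) gives a $G$-equivariant exact sequence
\begin{equation}\label{eq:global}
0\to T\to M\coloneqq H^0(Z,\cM)\to H^0(Z,\cM[1/p])\to0.
\end{equation}
In particular, $M$ is $p$-divisible.

On $U$, the sheaf $\cT$ is associated to the $A$-module $T$. We write $\cB$ and $\cB_r$ for the sheaves on $U$ associated to $B$ and $B_r$. If $N$ is a $p$-power torsion $A$-module, then $\widetilde N$ vanishes on $X_K$. Since $X\setminus\Sigma=U\cup X_K$, there is an exact sequence
\begin{equation}\label{eq:local}
0\to H^0_\Sigma(N)\to N\to H^0(U,\widetilde N)\to H^1_\Sigma(N).
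\end{equation}

\textbf{Step 1}: We find a lift $\widetilde\omega\in H^0(U,\Olog_{X/W})$ of $\omega$ and an element $m_0\in M$ such that $m_0|_U=\lambda(\widetilde\omega)$.

By (3), the form $\omega$ defines a $G$-invariant global section of $\cM[1/p]$. Lift it to $m_0\in M$ by \eqref{eq:global}. Put $\cC=\sO_U\dlog\pi\subset\cT|_U$. The map $\lambda$ induces $\Olog_{U/\oo}\to\cM|_U/\cC$, and
\[
m_0|_U-\lambda(\omega)\in H^0(U,\cT/\cC).
\]
Take $c$ as in Lemma \ref{lem:constants}(3). There is an isomorphism $T\cong B[1/p]/cB$ sending $\dlog\pi$ to $1$. Thus $T/A\dlog\pi\cong B[1/p]/(A+cB)$. By Lemma \ref{lem:Hartogs} and \eqref{eq:local}, the difference above comes from an element of $T$. After subtracting that element from $m_0$, we have $m_0|_U\equiv\lambda(\omega)$ modulo $\cC$.

The kernel of $\Olog_{U/W}\to\Olog_{U/\oo}$ is generated by $\dlog\pi$ and is killed by $c$. Since $A\cap cB=cA$, we have $\cC\cong\sO_U/c\sO_U$. So $\lambda$ maps this kernel isomorphically onto $\cC$. Locally on $U$, there is therefore a unique lift $\widetilde\omega$ of $\omega$ with $\lambda(\widetilde\omega)=m_0$. By uniqueness, the local lifts glue.

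\textbf{Step 2}: For each $r\geq0$, we find $m\in M$ such that $pm=m_0$ and $m|_U\equiv\tau_r(\widetilde\omega)$ modulo $\cB_r\eps$.

Choose $m_1\in M$ with $pm_1=m_0$. By Proposition \ref{prop:tau}(1), the section $m_1|_U-\tau_r(\widetilde\omega)$ lies in the kernel of $p\colon\cM|_U/\cB_r\eps\to\cM|_U$. This kernel is $\cB\eps/\cB_r\eps\cong\cB/\cB_r$. By Lemma \ref{lem:Hartogs} and \eqref{eq:local}, the section is the class of $b\eps$ for some $b\in B$. We take $m=m_1-b\eps$.

\textbf{Step 3}: We show that $\sigma m-m\in\varpi_rB\eps$ for all $\sigma\in G$.

The image of $m$ in $H^0(Z,\cM[1/p])$ is $\omega/p$, which is invariant. Hence $\sigma m-m\in T$ by \eqref{eq:global}. By Proposition \ref{prop:tau}(2), its class in $T/\varpi_rB\eps$ vanishes on $U$. This quotient is isomorphic to $B[1/p]/B$, so it has no nonzero sections supported on $\Sigma$, by Corollary \ref{cor:Bhatt}(1). Thus the class is zero.

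\textbf{Step 4}: Let $V$ be the local ring of a vertical prime divisor on $Y$, and take $\ol V$ and $D$ as in Theorem \ref{thm:D}. Since $Z\to X$ is proper, $V$ dominates $\sO_{Z,z}$ for some $z\in Z$. Then $(\sO_{Z,z})^+\subset\ol V$, and we get a $D$-equivariant $B$-linear map
\[
M\to\Omega_{(\sO_{Z,z})^+}\to\Omega_{\ol V}.
\]
The image of $m$ lifts $\omega/p$ and is $D$-invariant modulo $\varpi_r\ol V\eps$. As $v(\varpi_r)\to1/(p-1)$, Theorem \ref{thm:D} gives $\omega\in\Lambda(V)$.
\end{proof}

\begin{lem}\label{lem:star}
Let $X=\Spec A$ be a model, and let $\Sigma\subset X_k$ be closed of codimension at least three in $X$. Then \eqref{eq:star} holds in each of the following cases:
\begin{enumerate}
\item $X$ is $+$-regular.
\item $X_k$ satisfies $(S_3)$ and is $F$-rational in codimension two.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), injectivity can be checked after localizing at the points of $X_k$. There $A\to B$ is a filtered colimit of split injections.

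In case (2), the scheme $X_k$ is normal by Serre's criterion, so it is a disjoint union of integral schemes. Let $z_1,\dots,z_l$ be the points of $\Sigma$ of codimension two in $X_k$. By $(S_3)$, the localization map
\[
H^2_\Sigma(A/\pi A)\to\bigoplus_{i=1}^lH^2_{z_i}(\sO_{X_k,z_i})
\]
is injective \cite[Lemma 3.4]{KS25}. We may therefore localize $A$ at some $z_i$. Then $S=A/\pi A$ is a two-dimensional $F$-rational local domain, say with maximal ideal $\mathfrak m$.

Choose a prime $\mathfrak q\subset B$ lying over $\pi A$. The domain $B/\mathfrak q$ is integral over $S$. The parameter ideals of $S$ are tightly closed, hence contracted from every integral extension domain \cite{HH94}. It follows that $H^2_{\mathfrak m}(S)\to H^2_{\mathfrak m}(B/\mathfrak q)$ is injective. This map factors through $H^2_{\mathfrak m}(B/\pi B)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
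We may take $X$ affine. Let $\omega$ be a global section of $\Omega^{[1]}_{X/\oo}(\log X_k)$, and let $U$ be the log smooth locus. By Remark \ref{rem:logsmooth}, $U_K$ is smooth and $\omega\in H^0(U,\Olog_{X/\oo})$. We check the three conditions of Theorem \ref{thm:key}.

Condition (1) is a hypothesis of Theorem \ref{thm:A}. In Theorem \ref{thm:B}, it holds because $X_k$ is normal and $k$ is perfect. Condition (2) is Lemma \ref{lem:star}. For (3), recall that on a variety with rational singularities in characteristic zero, every reflexive form extends regularly to a resolution. This is \cite[Corollary 1.8]{KeS21} over $\mathbb C$, and the general case follows by descending to a finitely generated field and extending scalars.

It remains to justify the special cases in Theorem \ref{thm:B}. An $F$-rational variety is Cohen--Macaulay. For $p>5$, a klt variety is strongly $F$-regular, hence $F$-rational, in codimension two \cite[Theorem 1.2]{ST20}, and a klt threefold is Cohen--Macaulay \cite[Corollary 1.3]{ABL22}.
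\end{proof}

\begin{rem}
Theorem \ref{thm:key} also applies with no condition on the special fiber. Suppose that $X$ is $+$-regular and regular in codimension two, and that $X_K$ has rational singularities. Taking $U=X_{\mathrm{reg}}$, we find that every section of $\Omega^1_{X/\oo}$ over $X_{\mathrm{reg}}$ extends with logarithmic poles to every proper birational model.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For (1), choose a model $Y$ that is proper and birational over both $X$ and $X'$. By Theorems \ref{thm:A} and \ref{thm:B} and Remark \ref{rem:logsmooth}, both sides equal $H^0(Y,\Omega^{[1]}_{Y/\oo}(\log Y_k))$.

For (2), let $\omega$ be the lift. Let $X_0$ be a component of $X_k$, put $d=\dim X_0$, and let $V_0$ be the local ring of a divisor over $X_0$. Choose an ideal of $\sO_{X_0}$ on whose blowup $V_0$ has a center of codimension one. Blow up the preimage of this ideal in $\sO_X$ and normalize. The local ring of the resulting model at the center of $V_0$ has dimension two.

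We apply resolution of excellent surfaces \cite{Lip78}, followed by embedded resolution of the special fiber. This gives a two-dimensional regular local ring $R$ of a proper birational model of $X$, with regular parameters $s,t$, such that
\[
\pi=st^n\ \text{ for some }n\geq0,\qquad R_{(s)}=\sO_{X,X_0},\qquad R/sR=V_0.
\]
Let $z_1,\dots,z_{d-1}\in R$ lift a separating transcendence basis of the residue field over $k$. Then $ds$, $dt$ and the $dz_i$ generate $\Omega^1_{R/\oo}$.

Let $N\subset\Omega^1_{L/K}$ be the $R$-module generated by $\dlog t$ and the $dz_i$. Since $\dlog s=-n\dlog t$, we have $\Lambda(R_{\mathfrak p})\subset N_{\mathfrak p}$ for every height one prime $\mathfrak p$. In particular, $N$ spans the $d$-dimensional space $\Omega^1_{L/K}$, so it is free. Theorem \ref{thm:B} now gives $\omega\in\bigcap_{\mathfrak p}N_{\mathfrak p}=N$. Reducing modulo $s$, we obtain $\omega|_{X_0}\in V_0\dlog t+\sum_iV_0\,dz_i$.
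\end{proof}

\begin{eg}\label{eg:cusp}
Let $p\geq5$ and $X=\Spec\oo[x,y]/(y^2-x^3-\pi)$. This model is regular of dimension two, hence $+$-regular, and it is smooth away from the cusp of $X_k$. The form $\omega=dx/y$ is regular on the smooth locus.

Put $t=y/x$ and $u=y^2/x^3$, so that $x=t^2/u$ and $\pi=t^6u^{-3}(u-1)$. Let $V$ be the divisorial valuation ring over the cusp with uniformizer $t$ and residue field $k(u)$. From
\[
6\dlog t=\Bigl(\frac3u-\frac1{u-1}\Bigr)du
\]
we get $\Lambda(V)=V\,du$. However, $\omega=t^{-1}\dlog x=-du/(3t(u-1))$ does not lie in $\Lambda(V)$.
\end{eg}

\section{Kummer cocycles}\label{sec:Kummer}

This section contains the Galois-theoretic estimate behind Theorem \ref{thm:D}.

\begin{nota}\label{nota:Kummer}
Let $V$, $L$, $\ol V$ and $D$ be as in Theorem \ref{thm:D}. Let $H=\ol L^D$ be the henselization of $L$, so that $D=\Gal(\ol L/H)$. Let $t_0$ be a uniformizer of $V$, and let $t_1,\dots,t_d\in V^\times$ lift a separating transcendence basis of the residue field $\ell$ of $V$ over $k$. The residues of $t_1,\dots,t_d$ form a $p$-basis of $\ell$.

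Fix compatible roots $t_i^{1/p^n}$, and define $\kappa_i\colon D\to\Z_p$ by
\[
\sigma\bigl(t_i^{1/p^n}\bigr)=\zeta_{p^n}^{\kappa_i(\sigma)}\,t_i^{1/p^n}.
\]
For $c=(c_0,\dots,c_d)\in\ol L^{\,d+1}$, write $\langle c,\kappa(\sigma)\rangle=\sum_ic_i\kappa_i(\sigma)$. Put
\[
H_n=H\bigl(t_0^{1/p^n},\dots,t_d^{1/p^n}\bigr),\qquad H_\infty=\bigcup_nH_n,\qquad I_n=\bigl(p^{-n}\Z\cap[0,1)\bigr)^{d+1}.
\]
For $a\in I_n$, set $t^a=\prod_it_i^{a_i}$, and let $e(a)$ be the least $e\geq0$ with $p^ea\in\Z^{d+1}$. For $x,y\in\ol L^\times$, we write $x\sim y$ if $|x/y-1|<1$.
\end{nota}

\begin{lem}\label{lem:tower}
\leavevmode
\begin{enumerate}
\item The $t^a$ with $a\in I_n$ form an orthogonal basis of $H_n$ over $H$, that is, $|\sum_ag_at^a|=\max_a|g_at^a|$ for $g_a\in H$.
\item For every $e\geq1$, there is $\theta_e\in H_{e-1}$ with $\zeta_{p^e}-1\sim\xi\theta_e$.
\item Let $g\in\ol L$ satisfy $|\sigma g-g|\leq\beta$ for all $\sigma\in\Gal(\ol L/H_\infty)$. For every $\beta'>\beta$, there is $g'\in H_\infty$ with $|g-g'|\leq\beta'$.
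\end{enumerate}
\end{lem}

\begin{proof}
(1) The values $|t_0^{a_0}|$ are distinct modulo $|H^\times|$, and the residues of the monomials $t_1^{a_1}\cdots t_d^{a_d}$ form a basis of $\ell^{1/p^n}$ over $\ell$. This gives orthogonality. It also shows that $H_n$ has uniformizer $t_0^{1/p^n}$ and residue field $\ell^{1/p^n}$.

(2) We have $\xi^{p-1}\sim-p$, and $(\zeta_{p^j}-1)^p\sim\zeta_{p^{j-1}}-1$ for $j\geq2$. With $q=p^{e-1}$, it follows that
\[
\Bigl(\frac{\zeta_{p^e}-1}{\xi}\Bigr)^{q}\sim\xi^{1-q}\sim(-p)^{(1-q)/(p-1)}\in H^\times.
\]
By the description of $H_{e-1}$ in (1), the last element is $\sim\theta_e^q$ for some $\theta_e\in H_{e-1}$. As the residue characteristic is $p$, the relation $x^q\sim y^q$ implies $x\sim y$.

(3) By successive approximation, every element of $\sO_{H_n}$ is congruent modulo $p$ to a finite sum of terms $x^pt^a$, with $x\in\sO_{H_n}$ and $a\in(p^{-n}\Z_{\geq0})^{d+1}$. Each term is a $p$-th power in $\sO_{H_{n+1}}$. So the completion of the henselian field $H_\infty$ is perfectoid.

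Let $H'$ be a finite Galois extension of $H_\infty$ containing $g$. By almost purity for perfectoid fields (\cite[\S6.6]{GR03}, \cite{Sch12}), the image of $\Tr\colon\sO_{H'}\to\sO_{H_\infty}$ contains the maximal ideal. Choose $x\in\sO_{H'}$ with $|\Tr x|>\beta/\beta'$. As in \cite{Tat67}, put $g'=\Tr(xg)/\Tr(x)$. Then
\[
g'-g=\frac{1}{\Tr x}\sum_{\sigma\in\Gal(H'/H_\infty)}\sigma(x)(\sigma g-g)
\]
has absolute value at most $\beta'$.
\end{proof}

For $c=0$ and a perfect residue field, the next statement is Le Borgne's theorem \cite{LB10}. The point for us is the bound on $c$.

\begin{prop}\label{prop:AxSen}
Let $g\in\ol L$, $c\in H^{d+1}$ and $\beta>0$. Suppose that
\[
\bigl|\sigma g-g-\xi\langle c,\kappa(\sigma)\rangle\bigr|\leq\beta\qquad\text{for all }\sigma\in D.
\]
Then $|\xi c_i|\leq\beta$ for all $i$, and $\inf_{h\in H}|g-h|\leq\beta/|\xi|$.
\end{prop}

\begin{proof}
It suffices to prove both bounds with $\beta$ replaced by an arbitrary larger number. The $\kappa_i$ vanish on $\Gal(\ol L/H_\infty)$. By Lemma \ref{lem:tower}(3), we may thus assume that $g\in H_n$ for some $n\geq1$. Write $g=\sum_{a\in I_n}g_at^a$ with $g_a\in H$, and put
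\[
\gamma=\max\Bigl\{\max_i|c_i|,\ \max_{a\neq0}|\theta_{e(a)}g_at^a|\Bigr\}.
\]
Since $|\theta_e|\geq1$, we have $|g-g_0|\leq\gamma$. So it is enough to show that $\gamma\leq\beta/|\xi|$. Suppose instead that $\gamma>\beta/|\xi|$.

As $[H_n:H]=p^{n(d+1)}$, for each $i$ there is $\sigma_i\in D$ with $\kappa_j(\sigma_i)\equiv\delta_{ij}$ modulo $p^n$ for all $j$. For $a\neq0$, put $b_i(a)=p^{e(a)}a_i\in\Z$. At least one of $b_0(a),\dots,b_d(a)$ is prime to $p$. With $e=e(a)$, we have
\[
\sigma_i(t^a)=\zeta_{p^e}^{b_i(a)}t^a,\qquad\bigl|\zeta_{p^e}^{b_i(a)}-1-b_i(a)\xi\theta_e\bigr|<|\xi\theta_e|.
\]
Let $J$ be the set of nonzero $a\in I_n$ with $|\theta_{e(a)}g_at^a|=\gamma$. We apply the hypothesis to $\sigma_i$, divide by $\xi$, and discard the terms of absolute value less than $\gamma$. This gives
\begin{equation}\label{eq:leading}
\Bigl|\sum_{a\in J}b_i(a)\,\theta_{e(a)}\,g_at^a-c_i\Bigr|<\gamma\qquad(0\leq i\leq d).
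\end{equation}
If $J$ were empty, this would contradict the definition of $\gamma$. So we may put $e=\max_{a\in J}e(a)\geq1$.

Let $N\subset H_n$ be the $H$-span of the $t^a$ with $e(a)=e$. It is stable under multiplication by $H_{e-1}$. The projection $H_n\to N$ along the other basis elements kills $H_{e-1}$, and by orthogonality it does not increase absolute values. In \eqref{eq:leading}, the element $c_i$ and the terms with $e(a)<e$ lie in $H_{e-1}$. The terms with $e(a)=e$ lie in $N$, because $\theta_e\in H_{e-1}$. Projecting, we get
\[
\Bigl|\theta_e\sum_{a\in J,\ e(a)=e}b_i(a)\,g_at^a\Bigr|<\gamma\qquad(0\leq i\leq d).
\]
By orthogonality, $p$ divides $b_i(a)$ for every $i$ and every $a\in J$ with $e(a)=e$. This is a contradiction.
\end{proof}

\section{The valuative criterion}\label{sec:criterion}

We keep Notation \ref{nota:Kummer} and use the results of Section \ref{subsec:Omega} with $B=\ol V$. For $y\in\ol L$ and $\sigma\in D$, put
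\[
\partial y(\sigma)=\chi(\sigma)\sigma y-y,\qquad\text{so that}\qquad\sigma\iota(y)-\iota(y)=\iota(\partial y(\sigma)).
\]
Recall that $\ker\iota=\xi^{-1}\ol V$ and $\ol V\eps=\iota\bigl((p\xi)^{-1}\ol V\bigr)$. We also have
\begin{equation}\label{eq:Kummer}
\sigma\bigl(\dlog t_i^{1/p^n}\bigr)-\dlog t_i^{1/p^n}=\iota\bigl(\kappa_i(\sigma)/p^n\bigr).
\end{equation}

\subsection{The relation among the Kummer cocycles}
By Nakayama's lemma, the finite $V$-module $\Omega^1_{V/W}$ is generated by $dt_0,\dots,dt_d$. Hence the $\dlog t_i$ generate $\Olog_{V/W}$, and we can write
\begin{equation}\label{eq:relation}
\dlog p=\sum_{i=0}^dr_i\dlog t_i\quad\text{in }\Olog_{V/W},\qquad r_i\in V.
\end{equation}
The vector $r=(r_i)$ is nonzero, because $\eps\neq0$ in $\Omega_{\ol V}$. Fix $j$ with $|r_j|=\max_i|r_i|$. When $V$ is wildly ramified, $r_j$ need not be a unit. The next lemma shows that $\langle r,\kappa\rangle$ is nevertheless close to the coboundary of an element whose leading term is known.

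\begin{lem}\label{lem:period}
There exist $y_0\in\ol L$, $w\in W^\times$ and a real number $\eta<1$ such that, for all $\sigma\in D$,
\[
\bigl|\langle r,\kappa(\sigma)\rangle-\partial y_0(\sigma)\bigr|\leq\eta|r_j|\qquad\text{and}\qquad\bigl|p\xi\,\chi(\sigma)\sigma y_0-w\bigr|\leq\eta.
\]
\end{lem}

\begin{proof}
Choose $n$ with $|p^n/\xi|<|r_j|$, and put $x=\sum_ir_i\dlog t_i^{1/p^n}\in\Omega_{\ol V}$. By \eqref{eq:relation}, we have $p^nx=\eps$. So $x$ is torsion, and Lemma \ref{lem:Omega} gives $y_0\in\ol L$ with $x=\iota(y_0/p^n)$. Computing $\sigma x-x$ by \eqref{eq:Kummer}, we find
\[
\langle r,\kappa(\sigma)\rangle-\partial y_0(\sigma)\in p^n\xi^{-1}\ol V.
\]
This gives the first inequality.

Next, $\iota(\chi(\sigma)\sigma y_0)=\sigma\eps=\eps$. With $y$ and $w$ as in Lemma \ref{lem:constants}(1), it follows that $\chi(\sigma)\sigma y_0-y\in\xi^{-1}\ol V$. Therefore
\[
|p\xi\,\chi(\sigma)\sigma y_0-w|\leq\max\{|p|,\,|p\xi y-w|\}<1.\qedhere
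\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:D}}
Assume (1), and write $\omega=\sum_la_l\dlog u_l$ with $a_l\in V$ and $u_l\in L^\times$. Then $m=\sum_la_l\dlog u_l^{1/p}$ lifts $\omega/p$. Moreover, $\sigma m-m\in\ol V\dlog\zeta_p=\xi\ol V\eps$ for all $\sigma\in D$. So (2) holds.

Now assume (2). By \eqref{eq:relation}, we have $\sum_ir_i\dlog t_i=0$ in $\Omega^1_{L/K}$. We can therefore write
\[
\omega=\sum_{i=0}^df_i\dlog t_i,\qquad f_i\in L,\quad f_j=0.
\]
It suffices to prove that $\mu_0\coloneqq\max_i|f_i|$ is at most $1$. Suppose that $\mu_0>1$.

\textbf{Step 1}: We approximate $\langle f,\kappa\rangle$ by a coboundary.

Choose $0\leq s<1/(p-1)$ with $|p|^s/|\xi|<\mu_0$, and take $m$ as in (2). Choose $n$ with $p^nf_i\in V$ for all $i$. The element
\[
m'=\sum_i(p^nf_i)\dlog t_i^{1/p^{n+1}}\in\Omega_{\ol V}
\]
is another lift of $\omega/p$. By Lemma \ref{lem:Omega}, we have $m'-m=\iota(y/p)$ for some $y\in\ol L$. Then \eqref{eq:Kummer} gives
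\[
\sigma m-m=\iota\bigl(p^{-1}(\langle f,\kappa(\sigma)\rangle-\partial y(\sigma))\bigr).
\]
By assumption, the left-hand side is the image under $\iota$ of an element of absolute value at most $|p|^s/|p\xi|$. Since $s\leq1$, the elements of $\ker\iota$ obey the same bound. Hence
\begin{equation}\label{eq:approx}
\bigl|\langle f,\kappa(\sigma)\rangle-\partial y(\sigma)\bigr|\leq|p|^s/|\xi|\qquad\text{for all }\sigma\in D.
\end{equation}

\textbf{Step 2}: We remove the cyclotomic twist.

Take $y_0$, $w$ and $\eta$ from Lemma \ref{lem:period}. After increasing $\eta<1$, we may assume that $|p|<\eta$ and $|p|^s/|\xi|\leq\eta\mu_0$. Put
\[
g=y/y_0,\qquad\mu=\max_i|f_i-gr_i|.
\]
Since $f_j=0$, we have $|gr_i|\leq|gr_j|\leq\mu$ for all $i$, and consequently $\mu_0\leq\mu$. The identity
\[
(\sigma g-g)\,\chi(\sigma)\sigma y_0=\partial y(\sigma)-g\,\partial y_0(\sigma),
\]
combined with \eqref{eq:approx} and the first inequality of Lemma \ref{lem:period}, yields
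\[
\bigl|(\sigma g-g)\,\chi(\sigma)\sigma y_0-\langle f-gr,\kappa(\sigma)\rangle\bigr|\leq\eta\mu.
\]
Dividing by $\chi(\sigma)\sigma y_0$ and using the second inequality of that lemma, we obtain
\begin{equation}\label{eq:untwisted}
\bigl|\sigma g-g-\xi pw^{-1}\langle f-gr,\kappa(\sigma)\rangle\bigr|\leq\eta\mu|p\xi|\qquad\text{for all }\sigma\in D.
\end{equation}

\textbf{Step 3}: We apply Proposition \ref{prop:AxSen} twice.

By \eqref{eq:untwisted}, we have $|\sigma g-g|\leq\mu|p\xi|$ for all $\sigma\in D$. The proposition with $c=0$ gives $\inf_{h\in H}|g-h|\leq\mu|p|<\eta\mu$. Choose $h\in H$ with $|g-h|\leq\eta\mu$, and set
\[
c_i=pw^{-1}(f_i-hr_i)\in H.
\]
Since $|r_i|\leq1$, we have $|(g-h)r_i|\leq\eta\mu$. It follows that $\max_i|c_i|=\mu|p|$, and \eqref{eq:untwisted} becomes
\[
\bigl|\sigma g-g-\xi\langle c,\kappa(\sigma)\rangle\bigr|\leq\eta\mu|p\xi|\qquad\text{for all }\sigma\in D.
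\]
The proposition now gives $\mu|p\xi|=\max_i|\xi c_i|\leq\eta\mu|p\xi|$. This is impossible, because $\mu>0$ and $\eta<1$. Hence $\mu_0\leq1$, and (1) holds.\qed

\end{document}
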